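\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\SE}{\mathscr{S}}
\newcommand{\BE}{\mathscr{BE}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
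\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

\title{Simple abelian varieties in the Andreotti--Mayer locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the simple principally polarized abelian varieties of dimension $g\geq 5$ whose theta divisor is singular in dimension at least $g-4$: they are Jacobians or bielliptic Prym varieties. It follows that exactly two components of the Andreotti--Mayer locus contain a simple abelian variety. We recover the curve from the translates of the theta divisor that contain the top-dimensional part of its singular locus.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In the moduli space $\mathcal{A}_g$ of principally polarized abelian varieties (ppav's) of dimension $g$, the \emph{Andreotti--Mayer locus} is the closed subset
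\[ \NN_{g-4}=\{(A,\Theta)\in\mathcal{A}_g \mid \dim\Sing\Theta\geq g-4\}\,. \]
By \cite{AM67}, the closure $\JJ_g$ of the locus of Jacobians is one of its irreducible components. To know how far this is from a solution of the Schottky problem, one has to find the other components. For $g\geq 5$, the known ones besides products are those described by Debarre \cite{Deb88}. They are two families $\EE_{g,0}$ and $\EE_{g,1}$ of bielliptic Prym varieties, and the families $\mathcal{A}^2_{t,g-t}$, $2\leq t\leq g/2$, of ppav's with a $t$-dimensional abelian subvariety of type $(1,\dots,1,2)$. Among these, only $\EE_{g,0}$ contains simple abelian varieties.

For $g=5$ this list is complete, by the theory of generalized Prym varieties \cite{Bea77,Deb88}. That method is not available for $g\geq 6$, and we refer to \cite[Sec.~3]{GH13} for the questions that have remained open. The smaller locus $\NN_{g-3}$ was determined recently: building on \cite{Che26}, Meng--Popa \cite{MeP26} and Huang--Jiang \cite{HJ26} prove that $\dim\Sing\Theta=g-3$ only for hyperelliptic Jacobians. Here we determine all simple abelian varieties in $\NN_{g-4}$:

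\begin{maintheorem}[\ref{Thm: classification}]\label{Main: classification}
Let $(A,\Theta)$ be a ppav of dimension $g\geq 5$ with $A$ simple. Then $\dim\Sing\Theta\geq g-4$ if and only if $(A,\Theta)$ is a Jacobian or belongs to $\EE_{g,0}$.
\end{maintheorem}

Thus a component missing from Debarre's list would have to consist entirely of non-simple abelian varieties:

\begin{maintheorem}[\ref{Cor: components}]\label{Main: components}
For $g\geq 5$, the irreducible components of $\NN_{g-4}$ that contain a simple abelian variety are $\JJ_g$ and $\EE_{g,0}$.
\end{maintheorem}

We make no claim about the non-simple members of $\NN_{g-4}$. The proof for $\NN_{g-3}$ rests on the fact that a subscheme $X$ has minimal cohomology class if no twist of $\II_X(2\Theta)$ by $\Pic^0(A)$ has higher cohomology \cite{MeP26,HJ26}. This hypothesis already fails for the singular locus of the theta divisor of a non-hyperelliptic Jacobian, whose class is twice the minimal one. We therefore allow finitely many exceptional twists. Let $\theta=c_1(\BO_A(\Theta))$.

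\begin{maintheorem}[\ref{Thm: transform}]\label{Main: transform}
Let $(A,\Theta)$ be a simple ppav of dimension $g$ and $X\subsetneq A$ a reduced closed subscheme of pure dimension $d\geq 1$. Suppose that $\II_X(2\Theta)\otimes P$ has no higher cohomology for all but finitely many $P\in\Pic^0(A)$. Then
\[ [X]=(e+1)\,\frac{\theta^{g-d}}{(g-d)!}\,, \]
where $e=\dim \HH^d(X,\BO_X(\Theta)\otimes P)$ for a general $P\in\Pic^0(A)$.
\end{maintheorem}

Suppose that $\dim\Sing\Theta=g-4$, and let $Y$ be the top-dimensional part of $\Sing\Theta$. Generic vanishing for Hodge modules shows that Theorem \ref{Main: transform} applies to $Y$. We deduce that the translates of $\Theta$ containing $Y$ form a surface. On a Jacobian this is the surface $C-C$ \cite{Wel86}. In general, we pair the differentials of two such translates by means of the inverse Hessian of $\Theta$. The result is a rational section of the Poincar\'e bundle, and its poles force the surface to be a sum of two curves. Either these curves have minimal class, or they are invariant under a point of order two. The second case leads to bielliptic Pryms, including those of the boundary locus $\SE_g$ of \cite{Pod23a,Pod23b}.

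Section \ref{Sec: Pryms} describes the bielliptic Pryms that occur. Section \ref{Sec: subvarieties} contains the proof of Theorem \ref{Main: transform} and three lemmas on sums of subvarieties. In Section \ref{Sec: singular} we apply these results to $\Sing\Theta$ and prove Theorems \ref{Main: classification} and \ref{Main: components}.

The ground field is $\CC$ throughout.

\section{Bielliptic Prym varieties}\label{Sec: Pryms}

The facts collected in this section come from \cite{Deb88}, \cite{Pod23a} and \cite{Pod23b}. Let $\BE_g\subset\mathcal{A}_g$ be the closure of the set of Pryms of \'etale double covers of bielliptic curves of genus $g+1$. For $g\geq 5$ its irreducible components are denoted by $\EE_{g,t}$, $0\leq t\leq g/2$. If $t\geq 1$, every member of $\EE_{g,t}$ has an abelian subvariety of dimension $t$. Hence the simple members of $\BE_g$ lie in $\EE_{g,0}$.

Let $E$ be an elliptic curve, or an irreducible rational curve with one node. Let $p:C''\to E$ be a double cover with ramification divisor $R''$, whose branch divisor $\Delta$ consists of $2g$ distinct smooth points. If $E$ is nodal, we require that $C''$ has one node, whose branches are preserved by the covering involution. The kernel $A'$ of $\Nm:JC''\to JE$ is an abelian variety of dimension $g$, on which the theta divisor of $C''$ induces a polarization $\theta'$ of type $(1,\dots,1,2)$. We write $K(\theta')\simeq(\mathbb{Z}/2)^2$ for the kernel of this polarization.

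Let $\delta$ be a square root of $\BO_E(\Delta)$, different from the one defining $p$ if $E$ is smooth. Then $\theta'$ descends to a principal polarization on
\begin{equation}\label{Equ: Prym quotient}
A'/\langle p^*\delta(-R'')\rangle\,,
\end{equation}
and this ppav is a bielliptic Prym. It lies in $\EE_{g,0}$ if $E$ is smooth \cite[Prop.~5.5.1]{Deb88}, \cite[Sec.~2.1]{Pod23a}. If $E$ is nodal, it lies in the locus $\SE_g\subset\BE_g$ \cite[Sec.~1]{Pod23b}. We use this in the following form.

\begin{proposition}\label{Prop: Pryms}
The ppav $A'/\langle\eta\rangle$ belongs to $\BE_g$ in each of the following cases.
\begin{enumerate}[(i)]
\item $(A',\theta')$ is the Prym variety of a double cover $N\to E$, where $N$ is smooth of genus $g+1$ and $E$ is elliptic, and $0\neq\eta\in K(\theta')$.
\item $N$ is a smooth hyperelliptic curve of genus $g$ with distinct Weierstrass points $w_0,w_\infty$, the map $\rho:A'\to JN$ is the \'etale double cover defined by $\BO_N(w_0-w_\infty)$, the class $\theta'$ is the pullback of the principal polarization, and $\eta\in K(\theta')\setminus\Ker\rho$.
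\end{enumerate}
\end{proposition}
\begin{proof}
In case (i) we have $K(\theta')=p^*E[2]$, and the three choices of $\delta$ in \eqref{Equ: Prym quotient} give its three nonzero elements.

In case (ii), let $C''$ be obtained from $N$ by gluing $w_0$ to $w_\infty$, and let $E$ be its quotient by the hyperelliptic involution. The group $JC''$ is the extension of $JN$ by $\CC^*$ with class $\BO_N(w_0-w_\infty)$. On the factors $\CC^*$, the map $\Nm$ is squaring and $p^*$ is the identity. So $\Ker\Nm\to JN$ is the cover $\rho$, and the polarizations agree \cite[Sec.~3]{Pod23b}. The two choices of $\delta$ differ by $-1\in\CC^*$, so the two points $p^*\delta(-R'')\in K(\theta')$ differ by the generator of $\Ker\rho$. Both map to $\BO_N(w_0-w_\infty)\neq 0$. They are therefore the two elements of $K(\theta')\setminus\Ker\rho$.
\end{proof}

\section{Subvarieties of simple abelian varieties}\label{Sec: subvarieties}

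\subsection{Preliminaries}

From here on $(A,\Theta)$ is a ppav of dimension $g$, with $A$ simple and $\Theta$ symmetric. Let $L=\BO_A(\Theta)$, let $\vt$ be its nonzero section, and put $\theta^{[i]}=\theta^i/i!$. We fix the isomorphism $(-1)^*L\simeq L$ for which $\vt$ is even. For $a\in A$ we write
\[ L_a=\BO_A(\Theta+a)\,,\quad \vt_a(x)=\vt(x-a)\,,\quad P_a=L_a\otimes L^{-1}\,,\quad M_a=L\otimes L_a\,. \]
Thus $L_a\otimes L_b\simeq M_{a+b}$. On a product of copies of $A$, a symbol such as $L(x-a)$ denotes the pullback of $L$ by the indicated morphism. Subvarieties are closed and irreducible, and their tangent spaces are viewed inside $T_0A$.

Every subvariety $Z$ of a simple abelian variety is geometrically nondegenerate \cite[Sec.~II]{Ran81}, \cite[Ch.~VIII]{Deb99}. We use the following consequences.
\begin{enumerate}[(N1)]
\item For a linear subspace $U\subset T_0A$ and a general $z\in Z$, we have $\dim(T_zZ+U)=\min(g,\dim Z+\dim U)$.
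\item For a subvariety $W$, we have $\dim(Z+W)=\min(g,\dim Z+\dim W)$.
\item If $\dim Z>0$ and $a$ lies outside a finite set, then $P_a$ is nontrivial on the normalization of $Z$. Every nonzero rational section of $P_a$ then has a pole along a divisor of the normalization.
\end{enumerate}

Let $X\subset A$ be a nonempty closed subscheme. Following Pareschi and Popa \cite{PP08}, its \emph{theta-dual} is the closed set
\[ V(X)=\{a\in A\mid X_{\mathrm{red}}\subset\Theta+a\}\,. \]
By (N2) we have $\dim V(X)\leq g-1-\dim X$. For a coherent sheaf $\mathcal F$ let
\[ \Psi(\mathcal F)=\RR\pr_{2*}\big(\pr_1^*\mathcal F\otimes L(x-a)\big)\,. \]
The derived fiber of $\Psi(\mathcal F)$ at $a$ is $\RR\Gamma(A,\mathcal F\otimes L_a)$. We have $\Psi(\mathcal F)=L\otimes\Phi(\mathcal F\otimes L)$, where $\Phi$ is the Fourier--Mukai transform \cite{Muk81}. In cohomology, $\Phi$ maps $\HH^{2i}$ isomorphically onto $\HH^{2g-2i}$, turns Pontryagin products into cup products, and sends $\theta^{[i]}$ to $(-1)^{g-i}\theta^{[g-i]}$ \cite[Ch.~16]{BL04}. Hence
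\begin{equation}\label{Equ: ch}
\ch_{g-i}\big(\Psi(\II_X)\otimes L^{-1}\big)=(-1)^{g-i}\,\theta^{[g-i]}\qquad\text{for } 0\leq i<g-\dim X\,.
\end{equation}

\subsection{The transform of an ideal sheaf}

In this subsection $X\subsetneq A$ is a nonempty closed subscheme and $S\subset A$ is a finite set such that
\begin{equation}\label{Equ: hypothesis}
\HH^i(A,\II_X\otimes M_\alpha)=0\qquad\text{for all } i>0 \text{ and } \alpha\notin S\,.
\end{equation}
For $S=\emptyset$, the symmetry argument of Lemma \ref{Lem: symmetry} and Corollary \ref{Cor: vanishing} is in \cite{MeP26} and \cite[Sec.~3]{HJ26}.

On $A^3$, with coordinates $(x,a,\alpha)$, let $\mathcal L=L(x-a)\otimes L(x+a-\alpha)$. The theorem of the cube gives
\begin{equation}\label{Equ: cube}
\mathcal L\simeq \big(L(x)\otimes L(x-\alpha)\otimes L(\alpha)^{-1}\big)\otimes\big(L(a)\otimes L(a-\alpha)\big)\,.
\end{equation}
Let $p(x,a,\alpha)=(a,\alpha)$ and $r(a,\alpha)=a$, and set $\mathcal E_X=\RR p_*(\mathcal L|_{X\times A^2})$. By \eqref{Equ: cube},
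\begin{equation}\label{Equ: EX}
\mathcal E_X\simeq \pr_2^*\mathcal G\otimes L(a)\otimes L(a-\alpha)\,,
\end{equation}
where $\mathcal G$ is a complex on $A$ with derived fibers $\RR\Gamma(X,M_\alpha)$. Over the open set $\{\alpha\notin S\}$, the complex $\mathcal E_X$ is a vector bundle and a quotient of the bundle $\mathcal E_A=p_*\mathcal L$. Multiplication by $\vt(x+a-\alpha)$ identifies $\Psi(\BO_X)$ with $\RR r_*\mathcal E_X$.

Consider the maps $j_1,j_2:X\times X\times A\to X\times A^2$ given by
\[ j_1(x,y,a)=(x,a,x+y)\,,\qquad j_2(x,y,a)=(y,a,x+y)\,, \]
and let $m=p\circ j_1=p\circ j_2$. Both pull $\mathcal L$ back to $\mathcal K=L(x-a)\otimes L(y-a)$, so they define morphisms
\[ \varepsilon_1,\varepsilon_2:\mathcal E_X\longrightarrow \RR m_*\mathcal K\,. \]
The same construction can be made with $a$ fixed. For $u\in \HH^i(X,L_a)$ it gives
\begin{equation}\label{Equ: epsilon}
\varepsilon_1(u)=u\boxtimes\vt_a\,,\qquad \varepsilon_2(u)=\vt_a\boxtimes u\qquad\text{in } \HH^i(X\times X,L_a\boxtimes L_a)\,.
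\end{equation}

\begin{lemma}\label{Lem: symmetry}
We have $\varepsilon_1=\varepsilon_2$ over $\{\alpha\notin S\}$. The same holds with $a$ fixed.
\end{lemma}
\begin{proof}
Over this open set $\varepsilon_1$ and $\varepsilon_2$ are morphisms of sheaves $\mathcal E_X\to m_*\mathcal K$, and it suffices to compare them on local sections of $\mathcal E_A$. The involution $\iota(x,a,\alpha)=(\alpha-x,a,\alpha)$ of $A^3$ satisfies $j_2=\iota\circ j_1$. It lifts to $\mathcal L$ by exchanging the two factors, so it acts on $\mathcal E_A$. After translation by a half of $\alpha$, its action on a fiber is that of $-1$ on $\HH^0(A,L^{2})$. This is a scalar, because second order theta functions are even. The section $\vt_a\vt_{\alpha-a}$ is fixed, so the scalar is $1$.
\end{proof}

\begin{corollary}\label{Cor: vanishing}
Let $a\notin V(X)$.
\begin{enumerate}[(i)]
\item If $S=\emptyset$, then $\HH^i(A,\II_X\otimes L_a)=0$ for all $i$.
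\item If $X$ is reduced of pure dimension $d\geq 1$, then $\HH^i(A,\II_X\otimes L_a)=0$ for all $i\neq d+1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $y\in X$ with $\vt_a(y)\neq 0$, and let $T$ be the finite set $X\cap(S-y)$. Restrict \eqref{Equ: epsilon} to $(X\setminus T)\times\{y\}$. By Lemma \ref{Lem: symmetry}, the restriction to $X\setminus T$ of a class $u\in\HH^i(X,L_a)$ is zero if $i>0$, and a scalar multiple of $\vt_a$ if $i=0$. This proves (i).

In case (ii) we can choose $y$ outside $S-\Sing X$, which has dimension less than $d$. Then $T$ consists of smooth points of $X$, so restriction to $X\setminus T$ is injective on $\HH^i$ for $i<d$. Thus $\HH^0(X,L_a)=\CC\vt_a$ and $\HH^i(X,L_a)=0$ for $0<i<d$.
\end{proof}

It remains to understand the top cohomology. We call a vector bundle on $A$ \emph{homogeneous} if it is an iterated extension of line bundles in $\Pic^0(A)$. These bundles are the Fourier--Mukai transforms of the sheaves of finite length \cite{Muk81}, so their direct summands are again homogeneous.

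\begin{theorem}\label{Thm: transform}
Let $X\subsetneq A$ be reduced of pure dimension $d\geq 1$ and satisfy \eqref{Equ: hypothesis}. Then $\Psi(\II_X)=R[-d-1]$ for a coherent sheaf $R$ with fibers $\HH^d(X,L_a)$. Let $e$ be its rank.
\begin{enumerate}[(i)]
\item $R$ is locally free outside $V(X)$, and has projective dimension at most $d+1$ at every point.
\item $R^{\vee\vee}\otimes L^{-2}$ is a homogeneous vector bundle.
\item If $e>0$, then $\HH^d(X,M_s)\neq 0$ for some $s\in S$.
\item $[X]=(e+1)\,\theta^{[g-d]}$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: The sheaf $R$.} The derived fibers of $\Psi(\II_X)$ have cohomology in degrees $0,\dots,d+1$ only. So locally $\Psi(\II_X)$ is a complex of free modules in these degrees. By Corollary \ref{Cor: vanishing}, outside $V(X)$ it is a vector bundle placed in degree $d+1$. Since $V(X)$ has codimension at least $d+1$, the acyclicity lemma \cite[I.1.8]{PS73} shows that the complex is exact in degrees $\leq d$. This gives $R$ and proves (i). Note that $R$ is also the top cohomology sheaf $\mathcal H^d(\Psi(\BO_X))$.

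\emph{Step 2: A splitting.} The set $\{x+y\notin S\}$ is dense in the reduced scheme $X\times X\times A$. By Lemma \ref{Lem: symmetry}, the map $\mathcal H^0(\mathcal E_X)\to m_*\mathcal K$ induced by $\varepsilon_1-\varepsilon_2$ is therefore zero everywhere. So $\varepsilon_1-\varepsilon_2$ factors through the truncation $\tau_{\geq 1}\mathcal E_X$. The cohomology sheaves of this truncation are supported on $A\times S$, on which $r$ is finite. Applying $\RR^dr_*$, we obtain morphisms
\[ R\longrightarrow \mathcal B\longrightarrow \RR^d(r\circ m)_*\mathcal K\,,\qquad\text{where } \mathcal B=r_*\mathcal H^d(\mathcal E_X)\,. \]
Outside $V(X)$, the only cohomology sheaves of $\Psi(\BO_X)$ are $\BO_A$ in degree $0$ and the bundle $R$ in degree $d$. There the K\"unneth formula identifies the last term with $R\oplus R$, and by \eqref{Equ: epsilon} the composite is $(\mathrm{id},-\mathrm{id})$. Hence $R$ is a direct summand of $\mathcal B$ over $A\setminus V(X)$.

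\emph{Step 3: Conclusion.} The sheaf $\mathcal H^d(\mathcal G)$ has finite length and fibers $\HH^d(X,M_\alpha)$. By \eqref{Equ: EX}, $\mathcal B$ is an iterated extension of line bundles $L\otimes L_s$ with $s$ in the support of this sheaf. This proves (iii). As $V(X)$ has codimension at least $2$, the projector of Step 2 extends to an idempotent endomorphism of $\mathcal B$. Its image is $R^{\vee\vee}$, which proves (ii).

Finally, $R$ and $R^{\vee\vee}$ agree in codimension $d$, so $\ch_d(R\otimes L^{-1})=e\,\theta^{[d]}$. This class is also $(-1)^{d+1}\Phi(\theta^{[g-d]}-[X])$, and (iv) follows.
\end{proof}

\subsection{Sums of subvarieties}

\begin{lemma}\label{Lem: summands}
Let $Z,W\subset A$ be subvarieties of positive dimension with $\dim Z+\dim W=g-1$. If $Z+W\subset\Theta$ and $Z-W\subset\Theta$, then $\dim\Sing\Theta\geq g-3$.
\end{lemma}
\begin{proof}
By (N2) we have $Z+W=Z-W=\Theta$. For general $(z,a)\in Z\times W$, the covectors $\dd\vt(z+a)$ and $\dd\vt(z-a)$ are thus nonzero, with the same kernel $T_zZ+T_aW$. For a general $a$, their ratio is a nonzero rational section of $P_{-2a}$ on $Z$. By (N3) it has a pole on the normalization, along which $\dd\vt(z-a)=0$. So there is a prime divisor $E\subset Z\times W$ dominating $W$ such that $z-a\in\Sing\Theta$ on $E$.

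Take a general point $(z,a)\in E$. Let $U_1$ and $U_2$ be the images of the tangent space of $E$ under the differentials of $z$ and $z-a$. Then $\dim U_1\leq\dim Z$ and $\dim U_2\leq\dim\Sing\Theta$. Let $D\subset Z$ be the fiber of $E$ over $a$. The space $T_zD$ has dimension $\dim Z-1$ and lies in $U_1\cap U_2$. Moreover $T_aW\subset U_1+U_2$. By (N1),
\[ g-2=\dim(T_zD+T_aW)\leq\dim(U_1+U_2)\leq\dim\Sing\Theta+1\,. \qedhere \]
\end{proof}

The next two lemmas are in the spirit of the classical theory of translation surfaces of Lie and Wirtinger.

\begin{lemma}\label{Lem: triangles}
Let $g\geq 6$ and let $T\subset A^3$ be a subvariety of dimension $3$, with projections $a_1,a_2,a_3:T\to A$. Suppose that $a_1+a_2+a_3$ is constant and that $\dim a_i(T)\leq 2$ for all $i$. Then $a_1(T)$ is a sum of two irreducible curves.
\end{lemma}
\begin{proof}
The maps $a_2$ and $a_3$ are injective on the fibers of $a_1$. If $\dim a_1(T)\leq 1$, then $a_1(T)$ is a curve and a general fiber maps onto both $a_2(T)$ and $a_3(T)$. The surface $a_2(T)$ then has infinite stabilizer, which is impossible as $A$ is simple. So each $a_i(T)$ is a surface.

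We work in a small analytic neighborhood of a general point of $T$, with indices modulo $3$. Let $\xi_i$ be a vector field spanning $\Ker \dd a_i$, and let
\[ v_i=\dd a_{i+1}(\xi_i)=-\dd a_{i-1}(\xi_i)\,. \]
Let $U_i$ be the tangent plane of $a_i(T)$ and $U_i'\supset U_i$ its second osculating space. Then $\dim U_i'\leq 5<g$, and $U_i'$ is constant on the fibers of $a_i$. The vector $v_i$ is tangent to the image under $a_{i+1}$ of such a fiber, which is an algebraic curve. By (N1) we may thus assume
\begin{equation}\label{Equ: not osculating}
v_i\notin U_i'\,.
\end{equation}
On the other hand $v_{i-1},v_{i+1}\in U_i$. Hence the $v_i$ are linearly independent, and so are the $\xi_i$. Let $\omega_1,\omega_2,\omega_3$ be the dual coframe, and consider the $T_0A$-valued forms $\eta_i=\omega_i\otimes v_i$. We have
\[ \dd a_i=\eta_{i-1}-\eta_{i+1}\,, \]
so $\Omega=\dd\eta_i$ does not depend on $i$. Computing with $\eta_1$ and with $\eta_2$ gives
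\[ -\Omega(\xi_2,\xi_3)=\omega_1([\xi_2,\xi_3])\,v_1=\xi_3(v_2)+\omega_2([\xi_2,\xi_3])\,v_2\,. \]
The right-hand side lies in $U_1'$, because $v_2$ takes values in $U_1$. By \eqref{Equ: not osculating} we get $\Omega(\xi_2,\xi_3)=0$. By symmetry $\Omega=0$.

Thus $\eta_i=\dd c_i$ for holomorphic maps $c_i$ to $A$ of rank one, and $a_1=c_3-c_2$ up to a constant. The image of $c_2$ is an arc, which is already traced out along a fiber of $a_2$. On that fiber $c_2=-a_1$ up to a constant, so the arc lies in an irreducible algebraic curve $C_2$. In the same way the image of $c_3$ lies in a curve $C_3$. The irreducible surfaces $a_1(T)$ and $C_3-C_2$ then agree up to translation.
\end{proof}

\begin{remark}
The lemma fails for $g=5$: take the triples of coplanar lines on a very general cubic threefold.
\end{remark}

\begin{lemma}\label{Lem: degree of sum}
Let $g\geq 4$ and $W=C+C'$ for irreducible curves $C,C'\subset A$. Let $G$ be the group of translations preserving both curves. Then $W$ determines the unordered pair $\{C,C'\}$ up to translation of each curve. The degree of $C\times C'\to W$ is $2|G|$ if $C'$ is a translate of $C$, and $|G|$ otherwise.
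\end{lemma}
\begin{proof}
The tangent lines of each curve span $T_0A$. So at a general point $(x,x')$, the osculating planes of $C$ and $C'$ span a space of dimension $4$. The second fundamental form $\mathrm{Sym}^2T_wW\to T_0A/T_wW$ at $w=x+x'$ therefore has a one-dimensional kernel, spanned by the product of the two tangent directions. Hence this pair of direction fields depends only on $W$. So does the pair of integral curves $\{C+x',\,x+C'\}$ through $w$, which proves the first assertion.

Suppose that also $w=y+y'$ with $(y,y')\in C\times C'$. If $C+y'=C+x'$ and $y+C'=x+C'$, then $y-x=x'-y'\in G$. The only other possibility is $C+y'=x+C'$ and $y+C'=C+x'$. This occurs exactly when $C'$ is a translate of $C$, and it gives $|G|$ more preimages.
\end{proof}

\section{Theta divisors singular in dimension \texorpdfstring{$g-4$}{g-4}}\label{Sec: singular}

The notation is that of Section \ref{Sec: subvarieties}. Until the end of the proof of Proposition \ref{Prop: identification} we assume
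\[ g\geq 6\qquad\text{and}\qquad \dim\Sing\Theta=g-4\,. \]
Let $Y$ be the reduced union of the $(g-4)$-dimensional components of $\Sing\Theta$. We have $Y=-Y$. We write $\omega_Y$ for its dualizing sheaf and $V=V(Y)$ for its theta-dual.

\subsection{Hodge ideals and local equations}

The divisor $\Theta$ has rational singularities \cite{EL97}. The Hodge filtration on $\BO_A(*\Theta)$ starts with $F_0=L$ and $F_1=I_1\otimes L^2$, where $I_1$ is the first Hodge ideal of $\Theta$ \cite{MP19}. By \cite[Th.~28.2]{MP19}, the sheaves $I_1\otimes M_\alpha$ have no higher cohomology for any $\alpha\in A$.

\begin{lemma}\label{Lem: Hodge ideal}
The zero locus of $I_1$ is finite.
\end{lemma}
\begin{proof}
The zero scheme $X$ of $I_1$ is symmetric and supported in $\Sing\Theta$. Suppose $d=\dim X\geq 1$. By Corollary \ref{Cor: vanishing}(i), $\Psi(I_1)$ is supported on $V(X)$. By \eqref{Equ: ch} we have $\ch_{d+1}(\Psi(I_1)\otimes L^{-1})\neq 0$, so $V(X)$ has a component $W$ of dimension $g-1-d$. A $d$-dimensional component $Z$ of $X$ satisfies $Z\pm W\subset\Theta$. This contradicts Lemma \ref{Lem: summands}.
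\end{proof}

Let $B\subset A$ be an intersection of $g-5$ general very ample divisors. It is a smooth fivefold, and $\Gamma=Y\cap B$ is a reduced curve. By Bertini's theorem, $\Gamma$ is the one-dimensional part of $\Sing(\Theta\cap B)$.

\begin{lemma}\label{Lem: local forms}
At each point of $\Gamma$ there are analytic coordinates on $B$ in which $\Theta\cap B$ has equation $xy+h(u,v,w)$, with $h$ as in the following table:
\[
\begin{array}{c|l|l|c}
 & h & \text{ideal of } \Gamma & \text{order}\\ \hline
\mathrm{(a)} & uv & (x,y,u,v) & 0\\
\mathrm{(b)} & u^2+v^2w & (x,y,u,v) & 1\\
\mathrm{(c)} & uvw+u^k+v^l,\ k\geq 2,\ l\geq 3 & (x,y,u,v) & 2\\
\mathrm{(d)} & uvw+u^k,\ k\geq 2 & (x,y,u,vw) & 2\\
\mathrm{(e)} & uvw & (x,y,uv,uw,vw) & 2
\end{array}
\]
Each branch of $\Gamma$ is a coordinate axis. The last column gives the order of vanishing, on each branch, of the Hessian determinant in the four other coordinates.
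\end{lemma}
\begin{proof}
We use the following properties of the minimal exponent $\tilde\alpha$ of a hypersurface germ \cite{Sai94,MP20}. We have $\tilde\alpha\geq 2$ if and only if the first Hodge ideal is trivial, and $\tilde\alpha\geq 1$ if and only if the pair is log canonical. A germ of multiplicity $m\geq 2$ in $n$ variables has $\tilde\alpha\leq n/m$. Adding the square of a new variable increases $\tilde\alpha$ by $1/2$.

Hodge ideals commute with restriction to general hyperplane sections \cite[Th.~16.1]{MP19}. So by Lemma \ref{Lem: Hodge ideal}, a local equation $f$ of $\Theta\cap B$ has $\tilde\alpha(f)\geq 2$. If its Hessian had rank at most one, we would get $\tilde\alpha(f)\leq\max(5/3,\,1/2+4/3)<2$. Hence $f=xy+h(u,v,w)$ in suitable coordinates, with $\tilde\alpha(h)\geq 1$. Thus $\{h=0\}$ is a semi-log-canonical surface with a non-isolated singularity. By \cite[Th.~4.21]{KS88} and \cite{LR12}, the hypersurface germs with this property are (a)--(e). The last two columns are read off from the equations.
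\end{proof}

Let $Y^\circ\subset Y$ be the set of smooth points of the reduced set $\Sing\Theta$ at which the Hessian of $\vt$ has rank $4$. By Lemma \ref{Lem: local forms} it is open and dense in $Y$. By the Morse lemma with parameters, near a point of $Y^\circ$ the divisor $\Theta$ has equation $f=x_1x_2-x_3x_4$.

The ideal $I_1$ is trivial at such a point. To detect $Y$ we use the weight filtration, as in Olano's weighted Hodge ideals \cite{Ola23}.

\begin{proposition}\label{Prop: vanishing for Y}
The subscheme $Y$ satisfies \eqref{Equ: hypothesis} for some finite set $S$.
\end{proposition}
\begin{proof}
\emph{Step 1: A local computation.} Consider $\BO_A(*\Theta)$ as a mixed Hodge module \cite{Sai90}. Let $\mathcal W$ be the step of its weight filtration for which $\mathcal W/\BO_A$ is the intersection complex of $\Theta$. It equals $\BO_A(*\Theta)$ outside $\Sing\Theta$. It contains $F_0=L$, because $\Theta$ has rational singularities. We claim that $F_1\mathcal W=\II_Y\cdot f^{-2}$ near $Y^\circ$.

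The inclusion $\supset$ follows by differentiating $f^{-1}$. If it were strict, then $f^{-2}\in\mathcal W$ at some point of $Y^\circ$. Since $\mathcal W/\BO_A$ is a simple $\mathcal D$-module near that point, $\mathcal W$ is generated there by $f^{-1}$. On a transversal slice we would get
\[ f^{-2}\,\dd x_1\wedge\dots\wedge\dd x_4= h\, f^{-1}\,\dd x_1\wedge\dots\wedge\dd x_4+(\text{exact form on } \{f\neq 0\}) \]
with $h$ holomorphic. View $f$ as the determinant of a $2\times 2$ matrix, and integrate over the cycle $t\cdot \mathrm U(2)$ for small $t>0$. The left-hand side is the invariant volume form of $\mathrm{GL}_2$, so its integral is a nonzero constant. The integral of the right-hand side tends to $0$ with $t$. This proves the claim.

\emph{Step 2: Generic vanishing.} Let $j$ be the inclusion of the complement of $\Sing\Theta\setminus Y^\circ$ in $A$. Define a mixed Hodge module by
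\[ \mathcal M=\Ker\Big(\BO_A(*\Theta)\longrightarrow \mathcal H^0j_*j^*\big(\BO_A(*\Theta)/\mathcal W\big)\Big)\,. \]
Its Hodge filtration is induced from $\BO_A(*\Theta)$. By Step 1,
\[ F_0\mathcal M=L\qquad\text{and}\qquad F_1\mathcal M=(I_1\cap\II_Y)\otimes L^2\,. \]
One of the graded pieces of its de Rham complex is
\[ \big[\,\Omega_A^{g-1}\otimes F_0\mathcal M\longrightarrow\Omega_A^g\otimes F_1\mathcal M/F_0\mathcal M\,\big]\,, \]
placed in degrees $-1$ and $0$. As $L$ is ample, the $i$-th hypercohomology of its twist by $P_\alpha$ is $\HH^i(A,F_1\mathcal M\otimes P_\alpha)$ for $i>0$.

Let $\mathcal M'$ be a weight-graded piece of $\mathcal M$, with perverse sheaf $K$, and let $\CC_\alpha$ be the unitary local system underlying $P_\alpha$. By Saito's theory (see \cite{PPS17} for unitary twists), $\HH^i(A,\mathrm{gr}^F\mathrm{DR}(\mathcal M')\otimes P_\alpha)$ is the graded space associated to a filtration of $\HH^i(A,K\otimes\CC_\alpha)$. On a simple abelian variety, the twists of a perverse sheaf by all but finitely many rank one local systems have no cohomology in degrees $i\neq 0$ \cite{KW15,Sch15}. Since $\mathrm{gr}^F\mathrm{DR}$ is exact, $(I_1\cap\II_Y)\otimes M_\alpha$ has no higher cohomology for $\alpha$ outside a finite set. The same then holds for $\II_Y$, because $\II_Y/(I_1\cap\II_Y)$ has finite length by Lemma \ref{Lem: Hodge ideal}.
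\end{proof}

\subsection{The theta-dual of the singular locus}

\begin{proposition}\label{Prop: theta dual}
We have $[Y]=\theta^4/12$ and $\dim V=2$. Moreover:
\begin{enumerate}[(i)]
\item There are surfaces $V_i\subset V$ and integers $m_i>0$ such that the cycle $\sum m_iV_i$ is symmetric and has class $2\,\theta^{[g-2]}$.
\item There are $s\in A$ and $\sigma\in\HH^0(Y,\omega_Y\otimes M_s^{-1})$ such that, for every $a\notin V$, the section $\sigma\vt_{s-a}$ is nonzero and spans $\HH^0(Y,\omega_Y\otimes L_a^{-1})$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\dim V\leq 3$. Since $Y$ is symmetric, equality is excluded by Lemma \ref{Lem: summands}. So $\dim V\leq 2$.

By Proposition \ref{Prop: vanishing for Y}, Theorem \ref{Thm: transform} applies to $Y$ with $d=g-4$. The sheaf $R$ has projective dimension at most $g-3$, so its associated points have codimension at most $g-3$. It is locally free outside $V$, which has codimension at least $g-2$. Hence $R$ is torsion-free. The sheaf $\mathcal F=(R^{\vee\vee}/R)\otimes L^{-1}$ is supported on $V$. From Theorem \ref{Thm: transform}(ii) and \eqref{Equ: ch} we get
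\[ \ch_{g-3}(\mathcal F)=(e-1)\,\theta^{[g-3]}\,,\qquad \ch_{g-2}(\mathcal F)=(e+1)\,\theta^{[g-2]}\,. \]
The first class vanishes because $\dim V\leq 2$. So $e=1$, which gives the class of $Y$. The second class is that of the two-dimensional cycle of $\mathcal F$. This cycle is symmetric because $Y$ is, which proves (i).

By Theorem \ref{Thm: transform}(iii) and duality, there is a nonzero $\sigma\in\HH^0(Y,\omega_Y\otimes M_s^{-1})=\HH^d(Y,M_s)^\vee$ for some $s$. By \eqref{Equ: cube}, multiplication by $\vt(x+a-s)$ followed by $\sigma$ defines a morphism $R\to L\otimes L_s$. Its fiber at $a$ is
\[ \sigma\vt_{s-a}\in\HH^0(Y,\omega_Y\otimes L_a^{-1})=\HH^d(Y,L_a)^\vee\,, \]
which is nonzero for general $a$. The induced map $R^{\vee\vee}\to L\otimes L_s$ is a nonzero morphism of line bundles of class $2\theta$, hence an isomorphism. This proves (ii).
\end{proof}

\subsection{The inverse Hessian}

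On $Y^\circ$, the Hessian of $\vt$ is a nondegenerate quadratic form $Q$ on the normal bundle, with values in $L$. For local sections $f_1,f_2$ of $\II_Y$ we set
\[ \{f_1,f_2\}=Q^{-1}(\dd f_1,\dd f_2)\,. \]
This is a local section of $L^{-1}$ on $Y^\circ$, and it is $\BO_A$-linear in each argument. It may have poles along $Y\setminus Y^\circ$.

\begin{lemma}\label{Lem: bracket}
The product $\sigma\cdot\{f_1,f_2\}$ extends to a regular section of $\omega_Y\otimes M_s^{-1}\otimes L^{-1}$.
\end{lemma}
\begin{proof}
The sheaf $\omega_Y$ satisfies Serre's condition $S_2$, so regularity can be tested in codimension one. It therefore suffices to test it on a general curve $\Gamma=Y\cap B$. By adjunction, $\omega_Y|_\Gamma$ is $\omega_\Gamma$ twisted by a line bundle. Hence $\sigma|_\Gamma$ is regular at points of type (a), (b) and (c). At points of type (d) and (e) it has at most a simple pole on each branch.

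On $Y^\circ$ the sheaf $\omega_Y$ is the determinant of the normal bundle. So $\sigma^2\det Q$ is a section of the numerically trivial bundle $L^4\otimes M_s^{-2}$. Let $\Gamma_0$ be a component of $\Gamma$ on which $\sigma\neq 0$. By the last column of Lemma \ref{Lem: local forms}, $\sigma^2\det Q$ has no pole on the normalization of $\Gamma_0$. It therefore has no zero, so $\Gamma_0$ contains no point of type (b) or (c). In other words, $\sigma|_\Gamma$ vanishes identically near such points.

At the remaining points we check that the bracket itself is regular on $\Gamma$, using the generators of Lemma \ref{Lem: local forms}. We have $\{x,y\}=1$, and all other brackets involving $x$ or $y$ vanish. Type (a) is clear. In type (d), on both branches,
\[ \{u,u\}=0\,,\qquad\{u,vw\}=1\,,\qquad \{vw,vw\}=\begin{cases}-2&\text{if }k=2\,,\\ 0&\text{if }k>2\,.\end{cases} \]
In type (e) we have $\{uw,uw\}=0$ and $\{uw,vw\}=w$ on all three branches, and the other brackets follow by symmetry.
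\end{proof}

\begin{proposition}\label{Prop: sum of curves}
Each surface $V_i$ is a sum of two irreducible curves.
\end{proposition}
\begin{proof}
Let $O=\{(a,b)\in V_i\times V_i\mid s-a-b\notin V\}$. This open set is nonempty by (N2). For $(a,b)\in O$, the sections $\vt_a$ and $\vt_b$ vanish on $Y$. By Lemma \ref{Lem: bracket}, $\sigma\{\vt_a,\vt_b\}$ is a global section of
\[ \omega_Y\otimes M_s^{-1}\otimes L_a\otimes L_b\otimes L^{-1}\simeq\omega_Y\otimes L_{s-a-b}^{-1}\,. \]
Proposition \ref{Prop: theta dual}(ii) gives
\[ \sigma\,\{\vt_a,\vt_b\}=c(a,b)\,\sigma\,\vt_{a+b}\,,\qquad\text{with } \sigma\vt_{a+b}\neq 0\,. \]
Locally on $O$ we can compute $c$ by evaluating at a point of $Y^\circ$ where $\sigma\vt_{a+b}$ does not vanish. By the theorem of the cube, $c$ is thus a regular section over $O$ of the Poincar\'e bundle $L(a)\otimes L(b)\otimes L(a+b)^{-1}$.

We claim that $c\neq 0$. Let $z$ be a general point of a component $Z$ of $Y$ on which $\sigma\neq 0$. Since $\dim(Z-V_i)=g-2$, the conormal vector $\dd\vt(z-a)$ is nonzero for general $a\in V_i$. It vanishes on $T_aV_i$, because $z-V_i\subset\Theta$. If all these covectors lay in a plane, the annihilator $U$ of that plane would violate (N1) for $V_i$. So they span a subspace of dimension at least $3$ of the four-dimensional conormal space of $Y$ at $z$. Such a subspace is not isotropic for $Q^{-1}$, and the claim follows.

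For general $b\in V_i$, the section $c(\,\cdot\,,b)$ is a nonzero rational section of $P_b$ on $V_i$. By (N3) it has a pole along a curve. Hence the complement of $O$ in $V_i\times V_i$ has a component $T$ of dimension $3$. We embed $T$ in $A^3$ by $(a,b,s-a-b)$. All three projections take values in $V$, so Lemma \ref{Lem: triangles} applies. The image of the first projection is then a surface, hence equal to $V_i$, and it is a sum of two curves.
\end{proof}

\subsection{The classification}

To an irreducible curve $C\subset A$ we attach the class $\lambda_C=-\Phi[C]$. It is the pullback of the principal polarization under the map from $A=\Pic^0(A)$ to the Jacobian of the normalization of $C$. In particular it is integral and ample. We write $\chi(\lambda)=\lambda^g/g!$. If $\lambda_C=\theta$, then $(A,\Theta)$ is a Jacobian by the Matsusaka--Ran criterion \cite[Sec.~11.8]{BL04}.

\begin{proposition}\label{Prop: curve}
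Suppose that $(A,\Theta)$ is not a Jacobian. Then $V$ contains a symmetric surface $C+C$, where $C$ is an irreducible curve with $\lambda_C=2\theta$ whose stabilizer has order $2$.
\end{proposition}
\begin{proof}
Write $V_i=C_i+C_i'$, with associated classes $\lambda_i,\lambda_i'$. Let $\kappa_i$ be the degree of the sum map, and $n_i$ the order of the common stabilizer $G_i$ of the two curves. Applying $\Phi$ to Proposition \ref{Prop: theta dual}(i) gives
\begin{equation}\label{Equ: classes}
\sum_i \frac{m_i}{\kappa_i}\,\lambda_i\lambda_i'=\theta^2\,,\qquad\text{hence}\qquad \sum_i m_i\rho_i=1\,,\quad\text{where } \rho_i=\frac{\lambda_i\lambda_i'\theta^{g-2}}{\kappa_i\,g!}\,.
\end{equation}
The pushforward of $C_i$ to $A/G_i$ is $n_i$ times a curve. So the pullback of $\lambda_i$ under the dual isogeny, which has degree $n_i$, is $n_i$ times an integral ample class. Thus $\chi(\lambda_i)\geq n_i^{g-1}$, and likewise for $\lambda_i'$. Alexandrov's inequality for mixed discriminants gives
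\[ \rho_i\geq\frac{\big(\chi(\lambda_i)\chi(\lambda_i')\big)^{1/g}}{\kappa_i}\geq\frac{n_i^{2-2/g}}{\kappa_i}\,, \]
and the first inequality is strict unless $\lambda_i$ and $\lambda_i'$ are proportional to $\theta$.

By Lemma \ref{Lem: degree of sum}, $\kappa_i$ is $n_i$ or $2n_i$. Accordingly $\rho_i\geq 1$ or $\rho_i\geq 1/2$. In both cases equality forces $n_i=1$ and $\lambda_i=\theta$, which we have excluded. So \eqref{Equ: classes} has a single term, with $m_1=1$ and $\kappa_1=2n_1$. After translating the curves we have $V_1=C+C$.

From $n_1^{1-2/g}\leq 2$ and $g\geq 6$ we get $n_1\leq 2$. Moreover $\lambda_C^2=2n_1\theta^2$. Diagonalize the Hermitian form $\lambda_C$ with respect to $\theta$. The product of any two eigenvalues is $2n_1$, so $\lambda_C=\sqrt{2n_1}\,\theta$. Since $\lambda_C$ is integral, $n_1=2$.
\end{proof}

Curves of twice the minimal class were classified by Welters \cite{Wel87}. His use of the Torelli theorem reappears in the first case below. In the second case we need the inclusion $C+C\subset V$ once more.

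\begin{proposition}\label{Prop: identification}
If $(A,\Theta)$ is not a Jacobian, then it is one of the ppav's of Proposition \ref{Prop: Pryms}.
\end{proposition}
\begin{proof}
Let $C$ be as in Proposition \ref{Prop: curve}, with stabilizer $\{0,t\}$. Let $q:A\to\bar A=A/\langle t\rangle$ be the quotient and $\hat q:A'\to A$ the dual isogeny. The polarization $\theta'=\hat q^*\theta$ has type $(1,\dots,1,2)$, and $A=A'/\langle\eta\rangle$ for a nonzero $\eta\in K(\theta')$.

The curve $\bar C=q(C)$ has trivial stabilizer. Let $N$ be its normalization, $f:JN\to\bar A$ the induced homomorphism, and $\hat f:A'\to JN$ its dual. Since $q_*[C]=2[\bar C]$ and $\lambda_C=2\theta$, we have
\[ \hat f^*\theta_N=\theta'\,,\qquad\text{that is,}\qquad f\circ\hat f=q\circ\hat q\,. \]

\emph{Case 1: $\hat f$ is injective.} Then $A'$ is a proper abelian subvariety of exponent $2$ of $JN$. Let $\nu$ be its norm endomorphism \cite[Sec.~5.3]{BL04}. Then $\iota=1-\nu$ is an involution of $(JN,\theta_N)$, with $\iota\neq\pm1$ and $f\circ\iota=-f$. By the Torelli theorem there is a nontrivial involution $\tau$ of $N$ with $\tau_*=\pm\iota$. If $\tau_*=-\iota$, then $f\circ\tau_*=f$ and $\tau$ acts on $\bar C$ by a nontrivial translation, which is impossible. So $\tau_*=\iota$, and $A'$ is the Prym variety of $N\to E=N/\tau$. We have $\chi(\theta')=2^g$ if this cover is \'etale, and $\chi(\theta')=2^{g(E)}$ otherwise. Since $\chi(\theta')=2$, the curve $E$ is elliptic. This is case (i) of Proposition \ref{Prop: Pryms}.

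\emph{Case 2: $\hat f$ is not injective.} Since $\chi(\theta')=2$, the kernel has order $2$ and the image is principally polarized. As $(JN,\theta_N)$ is indecomposable, $\hat f$ is an isogeny. It is the double cover defined by the generator $\mu$ of $\Ker f$. We have $\eta\notin\Ker\hat f$, because $(A,\Theta)$ is not a Jacobian.

Since $C+C$ is symmetric, $-C$ is a translate of $C$ by Lemma \ref{Lem: degree of sum}. Hence $N$ has an involution acting by $-1$ on $\HH^0(N,\omega_N)$, so $N$ is hyperelliptic. We embed $N$ in $JN$ using a Weierstrass point, and write $W_k=-W_k$ for the sum of $k$ copies of $N$. It remains to show that $\mu$ is a difference of two Weierstrass points.

Choose a translate $\Theta_N$ of $W_{g-1}$ with $\hat f^*\BO(\Theta_N)\simeq\hat q^*L$. The base locus of the pencil $|\hat q^*L|$ is
\[ \hat q^{-1}\big(\Theta\cap(\Theta+t)\big)=\hat f^{-1}\big(\Theta_N\cap(\Theta_N+\mu)\big)\,. \]
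Applying $q\circ\hat q=f\circ\hat f$, we find $q(\Theta\cap(\Theta+t))=f(\Theta_N\cap(\Theta_N+\mu))$. The set $Y-(C+C)$ lies in $\Theta$ and is invariant under $t$. It follows that $f^{-1}(q(Y))+W_2$ lies in a translate of $W_{g-1}$. Now $\{x\mid x+W_2\subset W_{g-1}\}=W_{g-3}$, and $f^{-1}(q(Y))$ is invariant under $\mu$. Therefore
\[ \dim\big(W_{g-3}\cap(W_{g-3}+\mu)\big)\geq g-4\,. \]

Choose a subvariety $D\subset N^{g-3}\times N^{g-3}$ on which $\sum x_i-\sum x_i'=\mu$ and on which $\sum x_i$ has image of dimension at least $g-4$. At most one of the $x_i$, and at most one of the $x_i'$, is constant on $D$. Let $y_1,\dots,y_k:D\to N$ represent the $2g-6$ coordinates up to the hyperelliptic involution.

Any $g$ distinct points of the canonical image of $N$ are linearly independent. So at a general point of $D$, the differential of $\sum x_i-\sum x_i':N^{2g-6}\to JN$ has rank $\min(k,g)$. Its kernel has dimension at least $g-4$. Hence $k\leq g-2$, and the tangent lines of $N$ at the $y_j$ are independent. Write $\sum x_i-\sum x_i'=\sum l_jy_j$ on $D$, with $l_j\in\mathbb Z$. Differentiating, we see that $l_j=0$ whenever $y_j$ is nonconstant. Only the constant coordinates remain, and $0\in N$, so $\mu=w_0-w_\infty$ for two points of $N$. Since $\mu$ has order $2$, these are distinct Weierstrass points. This is case (ii) of Proposition \ref{Prop: Pryms}.
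\end{proof}

We now drop the standing assumptions of this section.

\begin{theorem}\label{Thm: classification}
Let $(A,\Theta)$ be a ppav of dimension $g\geq 5$ with $A$ simple. Then $(A,\Theta)\in\NN_{g-4}$ if and only if $(A,\Theta)$ is a Jacobian or belongs to $\EE_{g,0}$.
\end{theorem}
\begin{proof}
The loci $\JJ_g$ and $\EE_{g,0}$ are contained in $\NN_{g-4}$ \cite{AM67,Deb88}. Conversely, let $(A,\Theta)\in\NN_{g-4}$ be simple and not a Jacobian. By Section \ref{Sec: Pryms}, it suffices to show that $(A,\Theta)\in\BE_g$.

For $g=5$, the locus $\NN_{1}$ is the union of $\JJ_5$, $\BE_5$ and the locus of products \cite{Bea77,Deb88}. Let $g\geq 6$. We have $\dim\Sing\Theta\leq g-3$ by \cite{EL97}, with equality only for hyperelliptic Jacobians by \cite{MeP26} or \cite[Th.~1.1]{HJ26}. So $\dim\Sing\Theta=g-4$, and we conclude by Propositions \ref{Prop: identification} and \ref{Prop: Pryms}.
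\end{proof}

\begin{corollary}\label{Cor: components}
For $g\geq 5$, the irreducible components of $\NN_{g-4}$ that contain a simple abelian variety are $\JJ_g$ and $\EE_{g,0}$.
\end{corollary}
\begin{proof}
The non-simple ppav's form a countable union of closed subvarieties of $\mathcal A_g$. So if a component contains a simple abelian variety, its simple members are Zariski dense in it. By Theorem \ref{Thm: classification} it is then contained in $\JJ_g\cup\EE_{g,0}$.

Both loci are components of $\NN_{g-4}$ \cite{AM67,Deb88}. A very general hyperelliptic Jacobian is simple. It lies in $\JJ_g$, and by Proposition \ref{Prop: Pryms}(ii) it is isogenous to a member of $\EE_{g,0}$.
\end{proof}

\end{document}
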